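\documentclass[a4paper,oneside,reqno]{amsart}
\usepackage{amssymb,amsfonts}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\MCF}{multiple context-free}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\sA}{\mathsf A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Hom}{\operatorname{Hom}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

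\begin{document}

\title{A Muller--Schupp theorem for multiple context-free languages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated group has \MCF\ word problem if and only if it is virtually a free product of free abelian groups. No hypothesis on torsion, finite presentability or accessibility is needed. This answers a question of Ho.

In particular, every group with \MCF\ word problem is finitely presented and virtually torsion-free. It is finite if it is a torsion group, and virtually abelian if it is amenable.
\end{abstract}

\maketitle

\section{Introduction}

The word problem of a finitely generated group was first treated as a formal language by Anisimov \cite{Anisimov}, who showed that it is regular exactly when the group is finite. By the theorem of Muller and Schupp \cite{MS}, completed by Dunwoody \cite{Dunwoody}, it is context-free exactly when the group is virtually free. The \MCF\ languages of Seki, Matsumura, Fujii and Kasami \cite{Seki} contain further word problems: Salvati \cite{Salvati} found that of $\Z^2$, and Ho \cite{Ho} that of $\Z^n$ (see also \cite{GMS}). Kropholler and Spriano \cite{KS} showed that the resulting class of groups is closed under forming finite graphs of groups with finite edge groups. Ho \cite[Question 4]{Ho} asked which groups belong to this class.

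The published obstructions concern particular families. Gilman, Kropholler and Schleimer \cite{GKS} used semi-linearity to exclude nilpotent groups that are not virtually abelian, finite volume hyperbolic $3$-manifold groups, and many right-angled Artin groups. One reason that more is not known is that the usual pumping lemma fails for \MCF\ languages \cite{failure}. Duncan, Elder, Frenkel and Lyu \cite{DEFL} proved a Substitution Lemma to take its place, with word problems as a main motivation, and used it to exclude $F_2\times F_2$ in a new way.

In this article we answer Ho's question in full. We prove that \emph{a finitely generated group has \MCF\ word problem if and only if it has a finite index subgroup which is a free product of free abelian groups} (Theorem~\ref{thm:main}). Thus the known examples are the only ones.

The main difficulty is torsion. Pumping a derivation inserts powers of group elements, and says nothing when these elements have finite order. We have to exclude finitely generated infinite torsion groups, such as free Burnside groups, and also infinite locally finite subgroups whose generators may be very long. We deal with the first by random walks in Section~\ref{sec:identities}, and with the second by a Finiteness Lemma for grammars in Section~\ref{sec:finiteness}. Both rest on the counting arguments of Section~\ref{sec:prelim}. In Section~\ref{sec:relhyp} we deduce that the group is hyperbolic relative to virtually abelian subgroups, and in Section~\ref{sec:ends} that it is virtually abelian if it is one-ended. As in \cite{MS}, accessibility then finishes the proof. Applications are given in Section~\ref{sec:main}.

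Several ideas come from earlier work. The exchange of tuples between derivations is the mechanism of \cite{DEFL}, and its use in counting arguments goes back to the Interchange lemma \cite{Interchange}. Our description of idempotent contexts parallels that of loops in two-way transducers \cite{BGMP}. The Finiteness Lemma is in the spirit of Brown's theorem on locally finite semigroups \cite{Brown}, and one step of its proof resembles the construction of test sets for context-free languages \cite{KPR}.

\section{Preliminaries}

Write $\N_0=\{0,1,2,\dots\}$ and $[i,j]=\{i,\dots,j\}$. Until Section~\ref{sec:main}, $G$ is a finitely generated group with \MCF\ word problem. This property does not depend on the generating set, and passes to finitely generated subgroups and finite index overgroups \cite[Lemma 3]{GKS}. Fix a finite generating alphabet $\Sigma$, closed under formal inversion and containing a letter that represents $1$. Each element of the ball $B_n$ is then spelled by a word of length exactly $n$. We use the same symbol for a word and its value in $G$, and write $C_G(\cdot)$ for centralisers. Equations may contain constants from $G$.

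We use Kesten's theorems freely \cite{Kesten,Woess}: a symmetric random walk with finite generating support has spectral radius $1$ exactly when the group is amenable, and the induced walk on the cosets of an amenable subgroup has the same spectral radius.

\subsection{Multiple context-free grammars}
In a $k$-\MCF\ grammar each non-terminal derives $r$-tuples of words, for some \emph{rank} $r\leq k$, and the start symbol has rank $1$. A rule builds each entry of a tuple by concatenating letters and entries of the tuples derived at its children. Without changing $k$, we assume that every entry of a child is used exactly once, that the entries of each child are used in order, and that every non-terminal occurs in a complete derivation \cite{Seki,Kracht}. The $k$-\MCF\ languages are closed under homomorphism, inverse homomorphism and intersection with regular languages \cite{Seki}.

We often \emph{refine} a grammar by storing finite data in its non-terminals. They may record the states of a finite automaton at both ends of each entry. They may also record the state of a tree automaton, which lets us restrict to any set of derivation trees that is definable in monadic second-order logic \cite{TW}. Unless stated otherwise, derivations are taken in a fixed $k$-\MCF\ grammar for the word problem of $G$.

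\subsection{Cuts and pieces}
A node of a derivation tree of $w$ determines a factorisation
\[w=w_0u_1w_1\cdots u_rw_r,\]
where $(u_1,\dots,u_r)$ is the tuple derived at the node. We call this a \emph{cut}. The $u_i$ are its \emph{strands}, their ends are its \emph{cut points}, and their letters are \emph{inside}. If two cuts have the same non-terminal, the strands of one may be substituted into the other without leaving the language.

There is $\theta>0$ such that, if $N$ letters of $w$ are marked and $N$ is large, then some cut has between $\theta N$ and $N/2$ marks inside. To find it, descend from the root, always choosing the child with most marks. We call such a cut \emph{balanced}.

\begin{lemma}[Pieces]\label{lem:pieces}
There is an integer $b$ with the following property. Mark $N$ positions in $[1,n]$ and let $1\leq m\leq N/b$. Then the trivial words of length $n$ can be divided into at most $(bn/m)^{bm}$ families, each equipped with a partition of $[1,n]$ into at most $bm$ \emph{pieces}, so that
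\begin{enumerate}
\item each piece is a union of at most $b$ intervals and has at most $N/m$ marks;
\item a word which agrees on each piece with some member of the family is trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
In a derivation tree, repeatedly select a lowest node whose remaining subtree has more than $N/m$ marks, and remove that subtree. At most $m$ nodes are selected. Select also their least common ancestors. Partition the original tree into the selected nodes and the components of their complement. There are $O(m)$ parts, each with at most $N/m$ marks and boundedly many neighbours.

Regard each part as a single \emph{composite rule}. Its letters fill boundedly many intervals, which form a piece. Record the tree of composite rules, keeping only the lengths of their blocks of letters. Apart from these lengths there are $2^{O(m)}$ possibilities, and the $O(m)$ lengths sum to $n$. Words with the same record form a family, within which corresponding composite rules can be exchanged.
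\end{proof}

\subsection{Idempotent contexts}\label{subsec:contexts}
A \emph{context} at a non-terminal $\sA$ of rank $r$ is the part of a derivation tree between a node labelled $\sA$ and a proper descendant labelled $\sA$. It acts as a map on $r$-tuples, and we write $xy$ for $y$ placed below $x$. The \emph{shape} of $x$ is the map $\sigma\colon[1,r]\to[1,r]$ such that $u_i$ occurs in $x(u)_{\sigma(i)}$. We call $x$ \emph{idempotent} if $\sigma^2=\sigma$.

By Ramsey's theorem, any large set of nodes on a branch has a large subset with a common non-terminal, between which all contexts have one shape. This shape is idempotent. Hence a subtree with boundedly many marked letters, and sufficiently many letters in all, contains an idempotent context with at least one letter and no marked letter.

Let $x_0,\dots,x_n$ be contexts at $\sA$ with the same idempotent shape $\sigma$, where $n\geq1$. If $j$ is not in the image of $\sigma$ then $x_i(u)_j$ does not depend on $u$. It follows that, for $j$ in the image,
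\[(x_0\cdots x_n(u))_j=L_j\;x_n(u)_j\;R_j,\]
where $L_j=L_j(x_0,\dots,x_n)$ and $R_j=R_j(x_0,\dots,x_n)$ consist of letters of the $x_i$ and do not depend on $u$. We call these words the \emph{traces} of $(x_0,\dots,x_n)$. They satisfy
\begin{equation}\label{eq:traces}
L_j=L_j(x_0,x_1)\cdots L_j(x_{n-1},x_n),\qquad R_j=R_j(x_{n-1},x_n)\cdots R_j(x_0,x_1).
\end{equation}
If $x_1,\dots,x_{n-1}$ are replaced by any other sequence of contexts of shape $\sigma$, the derived word changes only in the traces. Replacing an idempotent context $x$ by $x^{n+1}$ inserts the $n$th powers of the traces of $(x,x)$, which together consist of the letters of $x$.

\subsection{Semi-linear sets}
A \emph{linear} subset of $\N_0^m$ has the form $v_0+\N_0v_1+\dots+\N_0v_t$, and $v_1,\dots,v_t$ are its \emph{periods}. Finite unions of linear sets are \emph{semi-linear}. These are exactly the sets definable in Presburger arithmetic \cite{GS}. The Parikh image of a \MCF\ language is semi-linear \cite{Vijay}. The bound in the next lemma is that of the weak pumping lemma of \cite{Seki}.

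\begin{lemma}\label{lem:semilinear}
For $g_i,a_i\in G$, the solutions in $\N_0^m$ of $g_0a_1^{n_1}g_1\cdots a_m^{n_m}g_m=1$ form a finite union of linear sets in which every period has at most $2k$ non-zero entries.
\end{lemma}

\begin{proof}
Conjugating the $a_i$, we may move all constants to the end. The words $\mathtt a_1^{n_1}\cdots\mathtt a_m^{n_m}$ that describe solutions form a $k$-\MCF\ language. By the proof of Parikh's theorem, the periods may be taken to count the letters of contexts. Let each non-terminal record, for each of its cut points, the last letter before that point. If $\mathtt a_i$ is not among these $2k$ or fewer letters, then its occurrences are all inside or all outside the cut, and the non-terminal determines which. A context is inside its upper cut and outside its lower cut, so it contains no $\mathtt a_i$.
\end{proof}

\section{Preliminary results: amenable subgroups, centralisers, big powers}\label{sec:prelim}

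\subsection{Counting solutions}

\begin{lemma}[Many substitutions]\label{lem:many}
There is $C_0$ such that the following holds for $L\geq C_0$. Consider an equation in variables $y_1,\dots,y_M$, each occurring once or twice, with constants of total length at most $M$. Let $Y$ be a non-empty set of words of length $L$. Suppose we are given at least $2^{-M}|Y|^M$ solutions in $Y^M$, and that in each of them at least $M/2$ indices are declared \emph{eligible}.

Then, for one of these solutions and one eligible $i$, there is $Y'\subseteq Y$ with $|Y'|\geq|Y|/L^{C_0}$ such that replacing $y_i$ by any member of $Y'$ gives a solution. The resulting trivial words have derivations which differ only in at most $C_0$ composite rules, each with at most $L$ letters.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:pieces} with all positions marked and $m=3M$. Some set of solutions, of density at least $(4(bL)^{3b})^{-M}$ in $Y^M$, has a common family and a common set of eligible indices. Each piece has at most $L$ positions, so it meets at most $2b$ variables. Thus all but $M/4$ variables meet at most $24b^2$ pieces. Among these, choose greedily a set $I$ of at least $M/(192b^3)$ eligible variables, no two of which meet the same piece.

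Fix the other variables so that the density does not decrease. For some $i\in I$, the set $Y'$ of values taken by $y_i$ has density at least $(4(bL)^{3b})^{-192b^3}$ in $Y$. Exchanging the pieces that meet $y_i$ changes no other variable.
\end{proof}

\begin{proposition}\label{prop:amenable}
If $H\leq G$ is amenable then $|H\cap B_L|\leq L^{C_0}$ for $L\geq C_0$. Every finitely generated amenable subgroup of $G$ is virtually abelian.
\end{proposition}

\begin{proof}
Let $Y$ contain one word for each element of $H\cap B_L$. By Kesten's theorem, the solutions of $y_1\cdots y_M=1$ have density $e^{-o(M)}$. Each $y_i$ is determined by the others, so $|Y'|=1$ in Lemma~\ref{lem:many}. This gives the bound. If $H$ is finitely generated, it is therefore virtually nilpotent \cite{Gromov}, and so virtually abelian \cite[Theorem 5]{GKS}.
\end{proof}

\subsection{Centralisers}
Consider a word in which every variable occurs exactly twice, and substitute words for the variables. A cut \emph{separates} a variable if one occurrence lies within some $u_i$ and the other within some $w_j$. It \emph{disturbs} the variable if a cut point lies in, or at an end of, an occurrence. At most $4k$ variables are disturbed.

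\begin{lemma}\label{lem:pairing}
Choose the variables independently among words of prescribed lengths, so that the total length is $n$. Use measures of total mass at most $1$ which give each element of $G$ mass at most $\eta$. The choices that yield a trivial word with a cut separating some variable have measure $O(n^{2k}\eta)$, where the constant may depend on the number of variables.
\end{lemma}

\begin{proof}
There are $O(n^{2k})$ choices for the non-terminal, the cut points and the variable. Substitute the strands into a fixed cut with the same non-terminal. This gives an equation in which the variable occurs once, so its value is determined by the others.
\end{proof}

\begin{lemma}\label{lem:commute}
There is $C$ such that, if $\mu,\mu'$ are measures on $B_n$ with total mass at most $1$ and atoms at most $\eta$, then $(\mu\times\mu')\{(x,y)\mid xy=yx\}\leq(Cn^{2k}\eta)^{1/C}$.
\end{lemma}

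\begin{proof}
Call the left side $p$. Let $D$ be a large constant and $N=D^2$. Choose $x_1,\dots,x_N$ according to $\mu$ and $y_1,\dots,y_N$ according to $\mu'$. By two applications of Jensen's inequality, every $x_i$ commutes with every $y_j$ on a set of measure at least $p^{N^2}$. There the word
\[(x_1y_1\cdots x_Ny_N)\,(y_1\cdots y_D\cdot x_1y_{D+1}\cdots x_{N-D}y_N\cdot x_{N-D+1}\cdots x_N)^{-1}\]
is trivial. Mark the first letter of each $x_i$ in the first bracket, take a balanced cut, and colour $i$ according to whether its mark is inside.

Suppose no variable is separated. Then $i$ and $i+1$ have the same colour unless $x_i$, $y_i$ or $x_{i+1}$ is disturbed. Likewise $i$ and $i+D$ have the same colour unless $x_i$, $y_{i+D}$ or $x_{i+D}$ is disturbed. Arrange $[1,N]$ in a $D\times D$ array. All but $O(k)$ rows and columns are monochromatic, so all but $O(k^2)$ entries have one colour. This contradicts balance. Hence $p^{N^2}=O(n^{2k}\eta)$ by Lemma~\ref{lem:pairing}.
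\end{proof}

\begin{proposition}\label{prop:centralisers}
The centraliser of an element of infinite order is amenable. The centraliser of a non-amenable subgroup is locally finite.
\end{proposition}

\begin{proof}
If the first claim fails then, passing to a subgroup, we may assume that $G$ has exponential growth and a central element $t$ of infinite order. The set $\{(|w|,j)\in\N_0^2\mid w\in\Sigma^*,\ w=t^j\}$ is semi-linear, with finitely many $j$ for each $|w|$. So $t^j\in B_n$ implies $|j|=O(n)$.

Put $M=n^2$. Define \emph{blocks} $W_0^\pm=zt^{\pm M}z^{-1}$ and $W_{j+1}^\pm=zW_j^\pm W_j^\pm z^{-1}$, using a new variable $z$ each time. Thus $W_j^\pm$ has value $t^{\pm2^jM}$, and its variables are the nodes of a binary tree of height $j$. Let $D$ be a large constant, and give the cells $c$ of a $D\times D$ array distinct positive even numbers $j(c)$. Form the trivial word consisting of the $W^+_{j(c)}$ taken row by row, followed by the $W^-_{j(c)}$ taken column by column.

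Choose the variables uniformly in $B_n$. For large $n$, Lemma~\ref{lem:pairing} gives a choice for which no cut separates a variable. Mark the first letter of each of the $2D^2$ blocks and take a balanced cut. Colour a node $1$ if its first letter is inside and $0$ otherwise, and let $\epsilon_c^\pm$ be the colours of the roots. Count a leaf as disturbed also when its factor $t^{\pm M}$ contains a cut point. Adjacent undisturbed nodes have the same colour, so at most $12k$ edges join different colours.

Let $S$ be the number of leaves of colour $1$, counted with the sign of their block. Substitute the strands into a fixed cut with the same non-terminal. Since $t$ is central and the variables have total length $O(n)$, the inside letters of the factors $t^{\pm M}$ have exponent sum $O(n)$. Hence $|S|\leq4k+1$. On the other hand, $S$ differs from $\sum_c(\epsilon^+_c-\epsilon^-_c)2^{j(c)}$ by one signed power of $2$ for each edge joining different colours. So this sum is a signed sum of at most $16k+1$ powers of $2$. A signed binary expansion without adjacent terms has the least possible number of terms \cite{Reitwiesner}. Therefore $\epsilon^+_c\neq\epsilon^-_c$ for at most $16k+1$ cells.

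Now $\epsilon^+$ is constant on all but $2k$ rows, and $\epsilon^-$ on all but $2k$ columns. By balance, $\epsilon^+=1$ on at least $\theta D-O(k)$ rows and $\epsilon^-=0$ on at least $D/2-O(k)$ columns. For large $D$ these meet in more than $16k+1$ cells, a contradiction.

For the second claim, a finitely generated subgroup centralising a non-amenable subgroup is amenable, by Lemma~\ref{lem:commute} applied to balls. It is torsion by the first claim, and so finite by Proposition~\ref{prop:amenable}.
\end{proof}

\begin{lemma}\label{lem:probe}
If $a$ has infinite order, there is $e\geq1$ such that $C_G(a^e)$ contains $C_G(a^n)$ for all $n\geq1$. Moreover $C_G(a^e)$ is the image of a \MCF\ language.
\end{lemma}

\begin{proof}
Take a grammar for the trivial words $w\mathtt a^nw'\mathtt b^{n'}$. Here $w,w'$ are words over disjoint copies of $\Sigma$, and $\mathtt a,\mathtt b$ represent $a,a^{-1}$. Call an idempotent context \emph{pure} if it has at least one letter and all its letters are $\mathtt a$ or $\mathtt b$. For each non-terminal and shape admitting one, fix a pure context $t$, with $p$ letters $\mathtt a$ and $p'$ letters $\mathtt b$.

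If a derivation contains a pure context $x$ of this kind, replacing $x$ by $xt$ leaves $w$ and $w'$ unchanged. Comparing the two trivial words gives $wa^pw^{-1}=a^{p'}$. Let $e$ be a common multiple of those $p$ for which $p=p'$. The words $w$ arising from derivations with a pure context of a kind having $p=p'$ form a \MCF\ language, with image in $C_G(a^e)$. If $w$ commutes with a positive power of $a$, we can take $w'=w^{-1}$ and $n=n'$ arbitrarily large. Then a pure context occurs, and necessarily $p=p'$.
\end{proof}

Call two elements of infinite order \emph{equivalent} if they have non-trivial powers that commute. This is an equivalence relation by Propositions~\ref{prop:amenable} and~\ref{prop:centralisers}. From now on a \emph{class} means one of its equivalence classes. The group $G$ acts on the classes by conjugation. We write $g\alpha$ for this action and $E(\alpha)$ for the stabiliser of $\alpha$.

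\begin{lemma}\label{lem:E}
The group $E(\alpha)$ is amenable, and $\alpha$ is its set of elements of infinite order. It has a finitely generated free abelian normal subgroup $A(\alpha)$, which contains a non-trivial power of every element of $\alpha$ and whose centraliser has finite index in $E(\alpha)$.
\end{lemma}

\begin{proof}
Proposition~\ref{prop:amenable} bounds the ranks of free abelian subgroups. Let $B$ be one of maximal rank that meets $\alpha$. Every element of $\alpha$ has a non-trivial power in $B$, so $E(\alpha)$ acts on $B\otimes\Q$. The kernel $E_0$ consists of the elements that centralise a finite index subgroup of $B$. By Lemma~\ref{lem:probe} it centralises a single such subgroup $B'$, so it is amenable.

For $g\in E(\alpha)$ the group $E_0\langle g\rangle$ is amenable. Hence $\langle B,g\rangle$ is virtually abelian, and $g$ has a positive power in $E_0$. Torsion subgroups of $\mathrm{GL}_d(\Q)$ are finite, so $E_0$ has finite index. Let $A(\alpha)$ be the intersection of the finitely many conjugates of $B'$ in $E(\alpha)$. All the claims follow.
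\end{proof}

We choose these subgroups so that $A(g\alpha)=gA(\alpha)g^{-1}$.

\subsection{Big powers}

\begin{lemma}\label{lem:powerword}
If the elements $X(n)=g_0a_1^ng_1\cdots a_m^ng_m$, $n\in\N_0$, generate an amenable group, then this group is finitely generated.
\end{lemma}

\begin{proof}
Fix $s>C_0$. Let $J$ be the set of $n$ for which $X(n)$ is not a product of at most $2s$ elements $X(n')^{\pm1}$ with $n'<n$. By Lemma~\ref{lem:semilinear}, $J$ is Presburger definable, so it is finite or has positive density. The products $X(n_1)\cdots X(n_s)$, with $n_1<\dots<n_s\leq N$ in $J$, are distinct and have length $O(N)$. By Proposition~\ref{prop:amenable}, $J$ is finite.
\end{proof}

The following property was established for free groups by Baumslag \cite{Baumslag}.

\begin{proposition}[Big powers]\label{prop:bigpowers}
Let $m\geq1$ and $a_i\in\alpha_i$ for $i\in[1,m]$, where consecutive classes $\alpha_i$ are distinct. For each $g\in G$ there are only finitely many $n\in\N_0$ with $a_1^n\cdots a_m^n=g$.
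\end{proposition}

\begin{proof}
Take a counterexample with $m$ minimal. The solutions contain a progression $n_0+p\N_0$. Replace $a_i$ by the conjugate of $a_i^p$ by $a_1^{n_0}\cdots a_{i-1}^{n_0}$, and pass to further powers. Consecutive classes remain distinct, and now $a_i\in A(\alpha_i)$ and $a_1^n\cdots a_m^n=1$ for all $n\in\N_0$. Clearly $m\geq3$. Also $\alpha_m\neq\alpha_1$, since otherwise we could conjugate and merge two factors. Read indices modulo $m$.

For $l\neq i$ put $h_n=a_{i+1}^n\cdots a_{l-1}^n$ and $h'_n=a_{l+1}^n\cdots a_{i-1}^n$. We claim that
\begin{equation}\label{eq:diagonal}
h_n\alpha_l\neq\alpha_i\quad\text{for all large }n.
\end{equation}
This is equivalent to $h'_n\alpha_i\neq\alpha_l$, so we may assume that $h_n$ has $s\leq(m-2)/2$ factors. The case $s=0$ is clear. If $s>0$ and \eqref{eq:diagonal} fails, then by Lemma~\ref{lem:E} the element $h_n\cdot a_lh_n^{-1}a_l^{-1}$ takes some value infinitely often. Since $a_l\alpha_{l-1}\neq\alpha_{l-1}$, this is a counterexample with $2s<m$ factors. The claim follows.

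Define words with variable exponents, using new variables each time, by
\[X_i^0=a_i^x,\qquad X_i^{d+1}=a_i^y\,(X_{i+1}^d\cdots X_{i-1}^d)^{-1}\,a_i^{-y'}.\]
Consider the equation $X_1^{2k}a_1^{-x_0}=1$. Its subwords $X_i^d$ are the nodes of a tree, and we call $i$ the \emph{type} of the node. Let $V$ be the set of internal nodes. For $n\in\N_0$ and $\mathbf y\in\N_0^V$ there is a solution $s(n,\mathbf y)$, in which $x_0$ and all the $x$ equal $n$, and $y=y'=\mathbf y(v)$ at the node $v$. Every node of type $i$ then has value $a_i^n$.

Write the solution set as a union of $t$ linear sets as in Lemma~\ref{lem:semilinear}, and let $R>t|V|$. For $n$ in a suitable infinite set, we can colour each $\mathbf y\in[1,R]^V$ by a linear set containing all the $s(n,\mathbf y)$. At most $t|V|R^{|V|-1}$ points are alone in their colour on some line parallel to an axis. So there is a point $\mathbf y$ and, for each $v\in V$, a point $\mathbf y^v$ of the same colour that differs from $\mathbf y$ exactly at $v$. This linear set has a period $\pi$ which is positive at $x_0$ and zero at all $y,y'$.

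Fix a large $n$ in our infinite set, and let $X_v(\lambda)$ be the value of the node $v$ at $s(n,\mathbf y)+\lambda\pi$. Since $s(n,\mathbf y^v)+\lambda\pi$ is also a solution, $X_v(\lambda)$ commutes with a non-trivial power of $a_i$, where $i$ is the type of $v$. Thus $X_v(\lambda)\in E(\alpha_i)$, and this holds for leaves too.

The root takes infinitely many values as $\lambda$ varies. Hence so do all the nodes of some branch, which has $2k$ internal nodes. As $\pi$ has at most $2k$ non-zero entries, the branch has a node $v$, with child $v'$, such that $\pi$ vanishes on the other children of $v$. Let $i,l$ be their types. Then $h_nX_{v'}(\lambda)h'_n\in E(\alpha_i)$, so
\[h_nX_{v'}(\lambda)X_{v'}(0)^{-1}h_n^{-1}\in E(\alpha_i)\cap E(h_n\alpha_l).\]
By Lemma~\ref{lem:powerword} these elements generate an infinite, finitely generated, virtually abelian group. It contains an element of infinite order, so $\alpha_i=h_n\alpha_l$. This contradicts \eqref{eq:diagonal}.
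\end{proof}

Let $\cN$ be the abstract free product of all the $A(\alpha)$. Conjugating syllables gives an action $Y\mapsto g\cdot Y$ of $G$ on $\cN$. Let $\ev_n\colon\cN\to G$ be the equivariant homomorphism given by $a\mapsto a^n$ on each factor. Proposition~\ref{prop:bigpowers} says that
\begin{equation}\label{eq:ev}
\text{if $\ev_n(Y)$ takes some value for infinitely many $n\in\N_0$, then $Y=1$.}
\end{equation}

\section{Identities on finitely generated groups}\label{sec:identities}

\subsection{Finite conjugacy orbits}

\begin{lemma}\label{lem:uniform}
Let $H\leq G$ be finitely generated and non-amenable. Let $K$ be the group of elements of $G$ with finitely many $H$-conjugates. Then a finite index subgroup of $H$ centralises all of $K$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:centralisers}, $K$ is a directed union of finite $H$-invariant subgroups. Let $R$ be the normal subgroup of $H$ consisting of those $y$ for which $C_K(y)$ has finite index in $K$.

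Suppose the elements of $Y\subseteq H\cap B_L$ are distinct modulo $R$. Call $g\in K$ \emph{good} if the conjugates $y^{-1}gy$, $y\in Y$, are distinct. There is a finite $H$-invariant $K_0\leq K$ of which at least three quarters is good. Choose $g_0\in K_0$ and $y_1,\dots,y_M\in Y$ uniformly, and put $g_i=y_i^{-1}g_{i-1}y_i$. Declare $i$ eligible if $g_{i-1}$ is good. Each $g_i$ is uniform, so with probability at least $1/2$ there are at least $M/2$ eligible indices. Thus, for some fixed $g_0,g_M$, the equation $(y_1\cdots y_M)^{-1}g_0\,y_1\cdots y_M=g_M$ has at least $|Y|^M/(2|K_0|)$ such solutions. An eligible variable cannot be changed on its own. Taking $M$ large in Lemma~\ref{lem:many} gives $|Y|\leq L^{C_0}$.

So $H/R$ has polynomial growth. It is torsion by Lemma~\ref{lem:probe}, and hence finite \cite{Gromov}. Therefore $R$ is finitely generated, and centralises a finite index subgroup of $K$. A finite index subgroup of $R$ also centralises a set of coset representatives.
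\end{proof}

\subsection{Diffuse functions}
Let $\Gamma$ be a finitely generated group, and $T$ a finite symmetric list of generators half of which equal $1$. A \emph{walk of length $n$} is a uniformly random word of length $n$ over $T$. A quantity is \emph{negligible} if it is at most $\exp(-n^c)$ for some $c>0$ and all large $n$. A function $f\colon\Gamma\to G$ is \emph{diffuse} if $\max_g\PP(f(h)=g)$ is negligible, where $h$ is a walk of length $n$. We call a homomorphism (non-)amenable if its image is.

\begin{lemma}\label{lem:junction}
Let $\psi,\psi'\colon\Gamma\to G$ be non-amenable homomorphisms which do not agree on any finite index subgroup. Then $h\mapsto\psi(h)\psi'(h)^{-1}$ is diffuse.
\end{lemma}

\begin{proof}
Let $\Gamma$ act on $G$ by $h*g=\psi(h)g\psi'(h)^{-1}$. The orbit of $1$ is infinite. By Cheeger's inequality \cite{Woess}, it suffices to show that for large $n$ no non-empty $\Omega\subseteq T^n*1$ has $|(t*\Omega)\setminus\Omega|\leq n^{-1/3}|\Omega|$ for all $t\in T$. Suppose $\Omega$ is such a set.

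The \emph{span} of a non-empty subset of $G$ is the smallest coset of a subgroup that contains it. Suppose $g_0,\dots,g_j\in T^{2n}*1$ have finite span, and each lies outside the span of its predecessors. Then the $2^j$ ordered subproducts of the elements $g_ig_0^{-1}$ are distinct, have length $O(jn)$, and lie in a finite group. By Proposition~\ref{prop:amenable},
\begin{equation}\label{eq:chain}
j<\kappa,\quad\text{where $\kappa=O(\log n)$ is an integer depending only on $n$.}
\end{equation}

If a tuple has infinite span, then the image under $\psi$ of its stabiliser centralises an infinite finitely generated group, and so is amenable. By Kesten's theorem there is therefore $c>0$ such that every finite set $\Xi$ of such tuples has $|(t*\Xi)\setminus\Xi|\geq c|\Xi|$ for some $t\in T$. Put $s=\lfloor n^{1/6}\rfloor$. It follows that only a proportion $O(n^{-1/6})$ of $\Omega^{s+1}$ has infinite span. In each other tuple, at most $\kappa$ entries lie outside the span of the remaining ones. By averaging, there are $s$ points whose span $Q$ is finite and misses only a proportion $O(\kappa n^{-1/6})$ of $\Omega$.

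The same estimate holds for $z^{-1}*Q$ whenever $z\in T^\kappa$. Intersect $\Omega\cap Q$ with these cosets one at a time. The set shrinks at most $\kappa$ times, as we see by choosing a removed point each time and applying \eqref{eq:chain} in reverse order. So some $g\in\Omega$ survives, and $T^\kappa*g\subseteq Q$. By \eqref{eq:chain} again, $T^j*g$ and $T^{j+1}*g$ have the same span for some $j<\kappa$. This span is finite and $\Gamma$-invariant, a contradiction.
\end{proof}

The next result shows, for example, that a non-amenable subgroup of $G$ cannot have finite exponent.

\begin{proposition}\label{prop:diffuse}
Let $\psi_1,\dots,\psi_m\colon\Gamma\to G$ be non-amenable homomorphisms, where $m\geq1$, and let $\epsilon_j=\pm1$. Suppose that $\psi_j$ and $\psi_{j+1}$ do not agree on a finite index subgroup whenever $\epsilon_j\neq\epsilon_{j+1}$. Then $f(h)=\psi_1(h)^{\epsilon_1}\cdots\psi_m(h)^{\epsilon_m}$ is diffuse.
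\end{proposition}

\begin{proof}
We use induction on $m$. The case $m=1$ is Kesten's theorem. Replacing $h$ by $h^{-1}$ if necessary, assume $\epsilon_1=1$. Choose $c\in(0,1)$ which serves as exponent for the products over all non-empty proper subintervals of $[1,m]$. Put $\ell=\lfloor n^{c/2}\rfloor$, and write a walk of length $n$ as $h=pxq$, where $x$ and $q$ have length $\ell$. Let $g$ maximise $\rho=\PP(f(h)=g)$. We must show that $\rho$ is negligible.

\smallskip\noindent\emph{Step 1: changing two factors.} Put
\[F(X_1,\dots,X_m)=\prod_{j=1}^m\bigl(\psi_j(p)X_j\psi_j(q)\bigr)^{\epsilon_j},\]
so that $F=f(h)$ when $X_j=\psi_j(x)$ for all $j$. Let $i<l$. If this value is unchanged on replacing $X_i$ by $\delta_i\psi_i(x)$ and $X_l$ by $\delta_l\psi_l(x)$, then
\begin{equation}\label{eq:D}
\delta_i^{\epsilon_i}D\,\delta_l^{\epsilon_l}=D,\qquad\text{where }D=\psi_i(xq)\Bigl(\prod_{j\in J}\psi_j(h)^{\epsilon_j}\Bigr)\psi_l(xq)^{-1}.
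\end{equation}
Here $J$ consists of the indices strictly between $i$ and $l$, together with $i$ if $\epsilon_i=-1$ and $l$ if $\epsilon_l=1$. In particular $1\notin J$. Given $x$, the atoms of $D$ are uniformly negligible. If $J\neq\emptyset$ this holds by induction, since conditioning on $x,q$ costs a factor of at most $|T|^{2\ell}$. If $J=\emptyset$ it holds by Lemma~\ref{lem:junction} applied to $q$.

\smallskip\noindent\emph{Step 2: a trivial word.} The equation $F=g$ can be solved for any $X_i$, giving a word in which each other $X_j$ occurs once. Starting from $X_1$, substitute these expressions repeatedly to depth $2b$, with $b$ as in Lemma~\ref{lem:pieces}. At each internal node $v$ of the resulting tree, use independent copies $p_v,q_v$ of $p,q$. At the leaves put $X_j=\psi_j(x)$, and append one more leaf $\psi_1(x)^{-1}$, which we call the \emph{closing} leaf. Spell the images of all generators by words of one length. We obtain a word of fixed length $O(n)$, depending on $\omega=(x,(p_v,q_v)_v)$.

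By Jensen's inequality, with probability at least $\rho^{O(1)}$ we have $f(p_vxq_v)=g$ for all $v$. Then each node $X_j$ has value $\psi_j(x)$, and the word is trivial. Mark the letters of the leaves, and apply Lemma~\ref{lem:pieces} with the number of leaves as parameter. On a subevent $\cE$ of probability at least $\rho^{O(1)}n^{-O(1)}$, the word lies in one family. It suffices to show that $\PP(\cE)$ is negligible.

There are $O(1)$ pieces. So we can write $x=x_1yx_2$, with $y$ in a fixed position and of length at least a constant multiple of $\ell$, such that one piece $P$ contains the part of the closing leaf spelling $y$. This piece has no more marks than a single leaf, so it meets at most $2b$ leaves. Call a node \emph{touched} if $P$ meets a leaf belonging to it. There is a level of the tree at which every touched node $v$ has exactly one touched child $v'$. From now on $v$ ranges over the touched nodes of this level.

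\smallskip\noindent\emph{Step 3: exchanging the piece.} Let $\omega'$ be $\omega$ with $y$ replaced by an independent copy $y'$. Form the hybrid word which follows $\omega'$ on $P$ and $\omega$ elsewhere. With probability at least $\PP(\cE)^2$, both $\omega$ and $\omega'$ lie in $\cE$. In that case the hybrid is trivial, so its root has value $\psi_1(x_1y'x_2)$.

Let $Z_v$ be the value of $v'$ in the hybrid. Call $Z_v$ \emph{rare} if this value has probability at most $\eta=\exp(-\ell^{c/2})$ given $\omega$. Neither $Z_v$ nor its rarity depends on $p_v,q_v$. The value of the root is determined by $\omega$ and the $Z_v$. So, given $\omega$, it has at most $\eta^{-2b}$ possible values when no $Z_v$ is rare. The probability that $\psi_1(x_1y'x_2)$ is one of them is negligible. It remains to show, for each $v$, that the event $\cE_v$ that $\omega,\omega'\in\cE$ and $Z_v$ is rare has negligible probability.

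Take a second, independent choice of $p_v,q_v$, keeping everything else. With probability at least $\PP(\cE_v)^2$, the event $\cE_v$ holds for both choices. The two hybrids are then trivial and differ only within $v$, so $v$ has the same value in both. The children of $v$ other than $v'$ have their original values. Hence \eqref{eq:D} holds for the indices of $v$ and $v'$, with the same $\delta_i,\delta_l$ and with two values $D,D'$. Thus $\delta_i$ commutes with $DD'^{-1}$ and $\delta_l$ commutes with $D'^{-1}D$.

Condition on $x$ and on the choices at nodes other than $v$. One of $\delta_i,\delta_l$ is a fixed translate of $Z_v$, which depends only on $y'$, and we are counting only its rare values. The elements $D,D'$ are independent of $y'$ and of each other, and have negligible atoms. All these elements have length $O(n)$. By Lemma~\ref{lem:commute}, $\PP(\cE_v)^2$ is negligible.
\end{proof}

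\subsection{Connected groups}
A \emph{coordinate} of a subgroup $\Gamma\leq G^s$ is a projection $\Gamma\to G$ followed by an inner automorphism. A \emph{word map} $G^s\to G^t$ is a map whose entries are products of variables, their inverses and constants. On $\Gamma$, any word map $f\colon G^s\to G$ can be written as
\begin{equation}\label{eq:normal}
f(h)=\psi_1(h)^{\pm1}\cdots\psi_m(h)^{\pm1}f(1),
\end{equation}
where the $\psi_j$ are coordinates.

\begin{definition}[Connected group]
A finitely generated group $\Gamma\leq G^s$ is \emph{connected} if every non-trivial amenable coordinate maps into some $A(\alpha)$, and any two non-amenable coordinates which agree on a finite index subgroup are equal.
\end{definition}

\begin{lemma}\label{lem:connected}
Every finitely generated $\Gamma\leq G^s$ has a connected subgroup of finite index.
\end{lemma}

\begin{proof}
The first condition can be arranged by Proposition~\ref{prop:amenable}. Let $\psi,\psi'$ be non-amenable projections, possibly equal. The elements with finite orbit under $g\mapsto\psi(h)g\psi'(h)^{-1}$, if there are any, form a coset $Kg_0$, where $K$ is as in Lemma~\ref{lem:uniform} for $H=\psi(\Gamma)$. So a finite index subgroup fixes all of them. Intersect these subgroups over all pairs.
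\end{proof}

For connected $\Gamma$, let $\cF(\Gamma)$ be the free product of the abelian groups $\Hom(\Gamma,A(\alpha))$, over all classes, and one infinite cyclic group for each non-amenable coordinate. Each element of $\cF(\Gamma)$ defines a function $\Gamma\to G$ by pointwise multiplication.

\begin{proposition}\label{prop:free}
Distinct elements of $\cF(\Gamma)$ define distinct functions.
\end{proposition}

\begin{proof}
Write a non-trivial element as $f=c_0\psi_1^{\epsilon_1}c_1\cdots\psi_m^{\epsilon_m}c_m$. Here the $\psi_j$ are non-amenable coordinates, $\epsilon_j=\pm1$, the $c_j$ lie in the free product of the groups $\Hom(\Gamma,A(\alpha))$, and $c_j\neq1$ whenever $\psi_j=\psi_{j+1}$ and $\epsilon_j\neq\epsilon_{j+1}$. The syllables of the $c_j$ are finitely many non-zero homomorphisms to free abelian groups. Let $\Gamma_0$ be the intersection of their kernels, and choose $z\in\Gamma$ outside each kernel. Then $c_j(z^N)=\ev_N(Y_j)$, where $Y_j\in\cN$ is non-trivial if $c_j$ is. If $m=0$ we are done by \eqref{eq:ev}.

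Otherwise, for $h\in\Gamma_0$ we have $f(z^Nh)=\prod_j\psi'_j(h)^{\epsilon_j}\cdot f(z^N)$, with $\psi'_j$ a conjugate of $\psi_j$. When $\epsilon_j\neq\epsilon_{j+1}$, the equality $\psi'_j=\psi'_{j+1}$ means that
\[\psi_j(h)\ev_N(Y_j)=\ev_N(Y_j)\psi_{j+1}(h)\quad\text{for all }h\in\Gamma.\]
Suppose this holds for infinitely many $N$. Applying \eqref{eq:ev} to $Y_j^{-1}(\psi_j(h)\cdot Y_j)$ shows that $\psi_j(\Gamma)$ fixes $Y_j$. A non-amenable group fixes no class, so $Y_j=1$ and $\psi_j=\psi_{j+1}$, which we excluded.

Hence, for some $N$, the function $\prod_j(\psi'_j)^{\epsilon_j}$ is diffuse by Proposition~\ref{prop:diffuse}. Since $\Gamma/\Gamma_0$ is abelian, a walk of length $n$ lies in $\Gamma_0$ with probability at least $n^{-O(1)}$. So $f$ is not constant on $z^N\Gamma_0$.
\end{proof}

Call two non-trivial coordinates \emph{linked} if they are equal or map into the same $A(\alpha)$.

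\begin{corollary}\label{cor:linked}
Let $f=\psi_1^{\pm1}\cdots\psi_m^{\pm1}$ be a product of coordinates of a connected group $\Gamma$.
\begin{enumerate}
\item\label{it:sub} If $f=1$ on $\Gamma$, then so is its subproduct over any set of indices closed under linking.
\item\label{it:cent} If $f(\Gamma)\subseteq C_G(a)$ with $a\in\alpha$, then $f(\Gamma)\subseteq A(\alpha)$. If $f(\Gamma)$ centralises a non-amenable subgroup, then $f=1$.
\end{enumerate}
\end{corollary}

\begin{proof}
For \eqref{it:sub}, retract $\cF(\Gamma)$ onto the relevant factors. For \eqref{it:cent}, note that $G$ acts on $\cF(\Gamma)$, permuting the factors. An element that centralises $f(\Gamma)$ fixes $f$, and hence each syllable of its reduced form. Now use Proposition~\ref{prop:centralisers}.
\end{proof}

\section{Finiteness Lemma}\label{sec:finiteness}

The contexts of a grammar generate subgroups of $G^s$ which need not be finitely generated. In this section we extend Lemma~\ref{lem:connected} to them.

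\subsection{Components}
The \emph{closure} $\cl X$ of $X\subseteq G^s$ is the set of tuples satisfying every equation that holds throughout $X$. A word map $f$ sends $\cl X$ into $\cl f(X)$.

\begin{lemma}\label{lem:monoid}
If $M$ is a submonoid of $G^s$, then the group $\langle M\rangle$ lies in $\cl M$.
\end{lemma}

\begin{proof}
Let $f\colon G^s\to G$ be a word map, and suppose $f(xh^ny)=1$ for all $n\in\N_0$. Choose $e\geq1$ so that each entry of $h^e$ is trivial or lies in some $A(\alpha)$. Then $f(xh^{en-1}y)=\ev_n(Y)f(xh^{-1}y)$ for some $Y\in\cN$. By \eqref{eq:ev}, $f(xh^{-1}y)=1$. Now use induction on the number of inverses in a product of elements of $M^{\pm1}$.
\end{proof}

\begin{definition}[Almost connected set]
Let $\cD$ be a finite set of connected groups. Two points of $\cl X$ are \emph{joined} if they are the ends of a finite sequence in which each consecutive pair lies in a set $f(\Delta)\subseteq\cl X$, for some $\Delta\in\cD$ and word map $f$. The equivalence classes are the \emph{$\cD$-components} of $\cl X$. We call $X$ \emph{almost connected} if, for some $\cD$, it meets only finitely many of them.
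\end{definition}

If $\Gamma$ is a group, translations by $\Gamma$ permute the components of $\cl\Gamma$. So the elements of $\Gamma$ joined to $1$ form a normal subgroup $\Gamma^0$, and the components meet $\Gamma$ in cosets of $\Gamma^0$.

\begin{lemma}\label{lem:generate}
If $X$ is almost connected then so is $\Gamma=\langle X\rangle$.
\end{lemma}

\begin{proof}
The set $X$ meets finitely many cosets of $\Gamma^0$, so $\Gamma=\Gamma^0\Gamma_1$ with $\Gamma_1$ finitely generated. Add to $\cD$ a connected subgroup of finite index in $\Gamma_1$.
\end{proof}

\subsection{Framed grammars}
A \emph{framed grammar} is a \MCF\ grammar over $\Sigma$ and two bracket symbols, in each word of which the brackets delimit exactly $s$ disjoint factors, called \emph{windows}. A sign is fixed for each of the $s$ windows. The \emph{value} of a derivation is the tuple in $G^s$ of the windows raised to these signs.

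We let non-terminals record which cut points lie in windows. We also put an identity letter at both ends of every entry of every rule, so that traces are non-empty. Contexts contain no brackets, since they can be repeated.

Fix a non-terminal and an idempotent shape. Let $\mathcal T$ be the set of contexts of this kind, and fix $t\in\mathcal T$. For $x_i\in\mathcal T$, let $\Phi(x_0,\dots,x_n)$ be the tuple formed by the traces that lie in windows, with each $R_j$ inverted. By \eqref{eq:traces},
\[\Phi(x_0,\dots,x_n)=\Phi(x_0,x_1)\cdots\Phi(x_{n-1},x_n).\]
So $M=\{1\}\cup\{\Phi(t,x,t)\mid x\in\mathcal T\}$ is a monoid. We call $\langle M\rangle$ a \emph{pump group}. Making one choice of $t$ for each kind of context, a grammar has finitely many pump groups.

\begin{lemma}\label{lem:shorten}
If all pump groups of a framed grammar are almost connected, then so is its set $X$ of values.
\end{lemma}

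\begin{proof}
Choose one $\cD$ for all the pump groups $\Gamma$, and let $q$ be a common multiple of the indices $[\Gamma:\Gamma^0]$. With notation as above put $\tau(x)=\Phi(x,t)$ and
\[\gamma(x,y)=\tau(x)^{-1}\Phi(x,y)\tau(y)=\Phi(t,x,t)^{-1}\Phi(t,xy,t)\in\Gamma.\]
A derivation containing $x_0\cdots x_n$ has value $F(\Phi(x_0,\dots,x_n))$, where the word map $F$ does not depend on the contexts between $x_0$ and $x_n$. In particular $F$ maps $\Phi(x_0,t)M\Phi(t,x_n)$ into $X$. By Lemma~\ref{lem:monoid} it maps $\tau(x_0)\Gamma\tau(x_n)^{-1}$ into $\cl X$.

On a long enough branch, take many nodes between which all contexts lie in one $\mathcal T$. Write $x_{ij}$ for the context between the $i$th and the $j$th. By Ramsey's theorem we may assume that, for $i<j<l<m$, each of $\gamma(x_{ij},x_{jl})$ and $\gamma(x_{ij},x_{lm})$ is constant modulo $\Gamma^0$. We obtain consecutive contexts $x_0,\dots,x_{2q}$ such that both $\Phi(x_0,x_1,\dots,x_{2q})$ and $\Phi(x_0,x_2,\dots,x_{2q})$ lie in $\tau(x_0)\Gamma^0\tau(x_{2q})^{-1}$. Deleting $x_1,x_3,\dots,x_{2q-1}$ therefore leaves the value in the same component. So every value is joined to that of a derivation of bounded height.
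\end{proof}

To apply this inductively we need a measure of complexity. A \emph{triple} in a derivation consists of three consecutive contexts at one non-terminal with one idempotent shape. Its \emph{excess} is the number of its traces lying in windows, minus the number of windows containing them. The \emph{span} of a triple in a window is the shortest factor containing all its traces in that window. Three triples with no nodes in common are \emph{aligned} if, in every window, their spans are disjoint and occur in the given order or its reverse.

\begin{lemma}\label{lem:aligned}
The group generated by the values of a framed grammar is generated by the values of derivations without three aligned triples.
\end{lemma}

\begin{proof}
Given three aligned triples, we can delete any of their middle contexts, and each deletion changes only the traces of its own triple. By induction on size, it suffices to express the value of the derivation through the values of the seven smaller ones.

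Multiply all eight values on the right by the inverse of the value of the smallest. Sort the windows into two groups according to the order of the spans, after applying the signs. The eight values become
\[(x^iy^jz^l,\ z'^ly'^jx'^i),\qquad i,j,l\in\{0,1\},\]
for some tuples $x,y,z,x',y',z'$. The group generated by those with $ijl=0$ contains $(x,x')$, $(y,y')$, $(z,z')$, and $(1,c)$ for each commutator $c$ of two of $x',y',z'$. So it contains $(1,c)$ for all $c$ in the commutator subgroup of $\langle x',y',z'\rangle$, and hence it contains $(xyz,z'y'x')$.
\end{proof}

\begin{theorem}[Finiteness Lemma]\label{thm:finiteness}
The set of values of any framed grammar is almost connected.
\end{theorem}

\begin{proof}
Each pump group is generated by the values of another framed grammar, which we call \emph{derived}. To construct it, fix a part $c$ of a derivation above the non-terminal and a part $u$ below it. Take the derivations $c\,t\,x\,t\,u$ with $x\in\mathcal T$, erase the old brackets, and put new brackets round those traces of $(t,x,t)$ that lay in windows. We treat $ct$ and $tu$ as composite rules and record shapes on the path between them. All triples of the derived grammar then lie within $x$.

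We claim that the values of a framed grammar generate an almost connected group. If the grammar has no triples then it has finitely many derivations, and Lemma~\ref{lem:generate} applies. Otherwise we use induction on the largest excess of a triple. Refinement does not increase this number. By Lemma~\ref{lem:aligned} we may therefore assume that no derivation has three aligned triples. This condition is definable in monadic second-order logic, because shapes and the order of letters are.

Let $\pi$ be a triple within $x$ in $c\,t\,x\,t\,u$. Each trace of $\pi$ consists of letters of $x$, so it lies in one trace of $(t,x,t)$. Suppose that in every old window all the traces of $\pi$ lie in a single trace $p$ of $(t,x,t)$. In the derivation $c\,t\,x\,t\,x\,t\,x\,t\,u$ each such $p$ becomes $p^3$, by \eqref{eq:traces}, and the three copies of $\pi$ are aligned. This is impossible. So the traces of $\pi$ occupy more new windows than old ones, and $\pi$ has strictly smaller excess in the derived grammar.

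By induction all the pump groups are almost connected, and the claim follows from Lemmas~\ref{lem:shorten} and~\ref{lem:generate}. For an arbitrary framed grammar, apply the claim to its derived grammars and use Lemma~\ref{lem:shorten} once more.
\end{proof}

\begin{corollary}\label{cor:finite}
Each $A(\alpha)$ has finite index in $E(\alpha)$. The centraliser of a non-amenable subgroup of $G$ is finite.
\end{corollary}

\begin{proof}
Centralisers are closed. Let $a\in\alpha$ and take $e$ as in Lemma~\ref{lem:probe}. Then $C_G(a^e)$ is almost connected. By Corollary~\ref{cor:linked}\eqref{it:cent}, each of its components lies in a coset of $A(\alpha)$. It has finite index in $E(\alpha)$, which proves the first claim. In the same way, a \MCF\ language whose image centralises a non-amenable subgroup has finite image.

Let $H$ be non-amenable. Choose $L\geq C_0$ and words $Y$ of length $L$ representing more than $(2L^2)^{C_0}$ elements of $H$, each once. For $g\in C_G(H)$ and large $M$, apply Lemma~\ref{lem:many} to
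\[y_1\cdots y_M\,g\,(y_1\cdots y_M)^{-1}g^{-1}=1.\]
We obtain $i$ and $Y'$, and $H'=\langle Y'^{-1}Y'\rangle$ is non-amenable by Proposition~\ref{prop:amenable}. Record $Y'$, the composite rules that meet $y_i$, and the positions in them that spell $y_i$ and $y_i^{-1}$. As $g$ varies there are only finitely many records.

Given a record, consider all derivations using one distinguished copy of each recorded rule, in which the recorded positions form two blocks in the recorded order. The factors $w$ between the blocks form a \MCF\ language, and $g$ is in its image. Exchanging the rules shows that $ywy^{-1}$ does not depend on $y\in Y'$, so the image centralises $H'$ and is finite. Thus $C_G(H)$ lies in a finite union of finite sets.
\end{proof}

\section{Relative hyperbolicity}\label{sec:relhyp}

For each non-terminal $\sA$ of the grammar for the word problem, let $U_\sA\subseteq G^r$ be the set of values of the tuples it derives. By Theorem~\ref{thm:finiteness} we can fix $\cD$ so that every $U_\sA$ meets finitely many $\cD$-components of its closure. Call a finite set $\cA$ of classes \emph{admissible} if they lie in distinct $G$-orbits, and every non-trivial amenable coordinate of a member of $\cD$ maps into a conjugate of some $A(\alpha)$ with $\alpha\in\cA$.

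\begin{proposition}\label{prop:relhyp}
If $\cA$ is admissible then $G$ is hyperbolic relative to $\{E(\alpha)\mid\alpha\in\cA\}$. In particular $G$ is finitely presented.
\end{proposition}

\begin{proof}
We find a finite relative presentation with linear relative Dehn function, which is the definition in \cite{Osin}. A \emph{relative word} is a word over $\Sigma\sqcup\bigsqcup_{\alpha\in\cA}E(\alpha)$, and $\hat d$ is the corresponding metric on $G$. A \emph{loop} is a trivial relative word. It is \emph{simple} if no two of its letters from the same $E(\alpha)$ are read in the same left coset of $E(\alpha)$.

\smallskip\noindent\emph{Step 1: spelling loops.} Write the elements of $E(\alpha)$ as $a_1^{n_1}\cdots a_d^{n_d}c$, with $(a_i)$ a basis of $A(\alpha)$ and $c$ in a finite transversal. We build a finite $\Sigma$-labelled directed graph $\cB$ with a base vertex. It has an edge from the base to itself for each letter of $\Sigma$. For each $\alpha$, each $c$ and each choice of signs, it has a circuit through the base which reads $d$ identity letters and then $c$. After the $i$th identity letter we attach a cycle reading $a_i^{\pm1}$. Mark the edges that leave the base. Relative words are spelled by closed paths at the base, with one mark per letter.

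Suppose we take a simple loop and go round some of the attached cycles more often, by $n$ times a fixed non-zero vector. The result cannot be trivial for all $n$. Indeed, this would give an identity $z_1^n\cdots z_m^n=1$ with $m\geq1$ and the $z_i$ in distinct classes, contrary to Proposition~\ref{prop:bigpowers}.

This has two consequences. By Lemma~\ref{lem:semilinear}, there are finitely many simple loops of each length. Secondly, let the non-terminals record vertices of $\cB$ at their cut points. Then, in a derivation of a simple loop, every idempotent context with a letter has a mark. So the number of letters in a subtree is bounded in terms of its number of marks.

\smallskip\noindent\emph{Step 2: shortcuts.} We claim that, for some $C$, every long enough simple loop has a \emph{shortcut}. By this we mean two vertices whose distance $\hat d$ is at most $C$ and is less than the lengths of both arcs between them.

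Classify subtrees by their non-terminal $\sA$, the vertices of $\cB$ at their cut points, and the component of $\cl U_\sA$ containing their value. Fix one subtree of each of the finitely many kinds, and let $N_0$ exceed the number of marks in each. A derivation of a long simple loop has a node with between $N_0$ and $N_1$ marks, for a constant $N_1$. Replacing its tuple $u$ by the fixed tuple $u'$ of the same kind gives a shorter loop. By Step 1 only finitely many pairs $(u,u')$ occur. For each, fix a sequence of points joining $u$ to $u'$ in $\cl U_\sA$. We may assume each step goes from $f(1)$ to a point of $f(\Delta)\subseteq\cl U_\sA$.

At each step, $w_0f(h)_1w_1\cdots f(h)_rw_r=1$ for all $h\in\Delta$. Write this in the form \eqref{eq:normal}. Each coordinate belongs to a strand. It is a projection conjugated by an element $q$ at bounded distance from the start of that strand, in the polygon given by $f(1)$. If two coordinates, with elements $q,q'$, are linked, then $\hat d(q,q')$ is bounded. For non-amenable coordinates this is because $q^{-1}q'$ lies in a fixed coset of a centraliser, which is finite by Corollary~\ref{cor:finite}. For amenable ones it lies in a fixed set $gE(\alpha)g'$ with $\alpha\in\cA$.

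Put $R_1=N_1$, $R_{j+1}=\lambda R_j$ and $C=R_{k+2}$, where $\lambda$ is a large constant. Suppose the loop has no shortcut. Read cyclically, it has at most $k$ gaps between strands. So for some $j\leq k+1$ each gap has at most $R_j$ marks or more than $R_{j+1}$. Join the strands across the short gaps, and extend to whole letters. This gives disjoint arcs of length $O(R_j)$, which we call \emph{clusters}. Since there is no shortcut, distinct clusters are at distance at least $R_{j+1}-2$.

We show by induction that no step changes the value of any cluster. If none has changed so far, then the clusters have their original relative positions, and each strand starts within distance $O(R_j)$ of the start of its cluster. For large $\lambda$, coordinates in different clusters are therefore not linked. By Corollary~\ref{cor:linked}\eqref{it:sub}, performing the step in just one cluster keeps the word trivial, so it preserves the value of that cluster.

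At the end some cluster has fewer marks and the same value. If $\lambda$ is large and the loop is long, its endpoints form a shortcut. This proves the claim.

\smallskip\noindent\emph{Step 3: area.} Choose $n_0\geq2C+3$ so that the claim applies to lengths above $n_0$. Take as relators the finitely many simple loops of length at most $n_0$. A loop of length $n$ which is not simple has, cyclically, the form $pvp'v'$, where $p,p'$ and the value $\bar v$ of $v$ lie in one $E(\alpha)$. It splits into the loops $v\bar v^{-1}$ and $(p\bar vp')v'$, whose lengths are positive and sum to $n$. Hence loops of length at most $n_0$ have area at most $n_0$. Any loop of length $n>n_0$ splits, in this way or along a shortcut, into two shorter loops of total length at most $n+2C$. By induction its area is at most $n_0\max\{1,n-2C-1\}$.

Finally, the $E(\alpha)$ are finitely presented by Corollary~\ref{cor:finite}, and hence so is $G$.
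\end{proof}

\section{One-ended groups}\label{sec:ends}

\begin{theorem}\label{thm:oneended}
If $G$ is one-ended then it is virtually abelian.
\end{theorem}

Throughout this section suppose that $G$ is one-ended and not virtually abelian. We first describe all cuts, and then construct trivial words with no balanced cut.

\subsection{The shape of a cut}
By Proposition~\ref{prop:relhyp}, $G$ acts as a non-elementary geometrically finite convergence group on its Bowditch boundary $\partial G$, a perfect metrisable compactum. We use the following standard facts \cite{Bowditch,Hruska,Tukia}.

Every sequence $g=(g_i)$ in $G$ has a subsequence which is constant or \emph{collapsing}. The latter means that there are points $g^+,g^-$ with $g_i\to g^+$ locally uniformly off $g^-$. If $g,f$ are collapsing and $g^-\neq f^+$, then $(g_if_i)$ is collapsing with points $g^+,f^-$. All elements of a class $\alpha$ have the same fixed set $\Lambda_\alpha$, of one or two points. The group $A(\alpha)$ acts cocompactly on $\partial G\setminus\Lambda_\alpha$, and its collapsing sequences have both points in $\Lambda_\alpha$. A point with infinite stabiliser lies in some $\Lambda_\alpha$, and its stabiliser then lies in $E(\alpha)$.

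\begin{lemma}\label{lem:peel}
Let $u$ be collapsing with $u^+\in\Lambda_\alpha$. On a subsequence, $u_i=a_iv_i$ with $a_i\in A(\alpha)$, where either $v$ is constant, or $v$ is collapsing with $v^+\notin\Lambda_\alpha$ and $v^-=u^-$.
\end{lemma}

\begin{proof}
Take $\zeta\notin G\Lambda_\alpha$. Choose $a_i$ so that $v_i=a_i^{-1}u_i$ sends $\zeta$ into a fixed compact set $K$ disjoint from $\Lambda_\alpha$. We may assume that $v$ is collapsing. If $v^+\notin\Lambda_\alpha$ then $(a_i)$ has no constant subsequence, and so $u^-=v^-$ as required.

Otherwise $v^+\in\Lambda_\alpha$, which forces $v^-=\zeta$. Fix $1\neq a\in A(\alpha)$. Then $u_i^{-1}au_i\zeta\in v_i^{-1}(aK)$ tends to $\zeta$. If this happens for three choices of $\zeta$ in succession, then $(u_i^{-1}au_i)$ has no collapsing subsequence. Some conjugate of $a$ then fixes three points, which is impossible.
\end{proof}

We work with formal sums of elements of $G$. An \emph{edge} is a sum $\pm([g]-[gs])$ with $s\in\Sigma$. An \emph{$\alpha$-parallelogram} is a sum $\pm([g]-[ga]-[ga']+[gaa'])$ with $a,a'\in A(\alpha)$. When a trivial word is drawn in the Cayley graph, the \emph{boundary} of a cut is the sum, over its strands, of the terminal point minus the initial point.

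\begin{proposition}\label{prop:boundary}
There are $\kappa$ and an admissible set $\cA$ such that the boundary of every cut is a sum of at most $\kappa$ edges and $\alpha$-parallelograms with $\alpha\in\cA$.
\end{proposition}

\begin{proof}
Replacing $\alpha$ by a fixed conjugate changes a parallelogram by boundedly many edges, and there are countably many classes. So it suffices to show that each sequence of cuts has a subsequence for which some $\kappa$ and some finite set of classes work. We pass to subsequences freely, and assume that the cuts have one non-terminal. Merging $w_r$ with $w_0$, we obtain sequences of \emph{sides} $u_l=(u_l^i)$ and $v_l=(v_l^j)$ with
\begin{equation}\label{eq:rectangle}
u_1^iv_1^j\cdots u_r^iv_r^j=1\quad\text{for all }i,j.
\end{equation}
The cuts are the polygons with $i=j$. We prove the assertion for all such systems by induction on $r$.

If $r=1$ the sides are constant. If $r>1$ and some side is constant, merge it with its two cyclic neighbours. This lowers $r$ and changes the boundaries by boundedly many edges. So assume that each $u_l$ is collapsing and each $v_l$ has distinct terms.

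Call $l\in[1,r-1]$ \emph{good} if $v_l^ju_{l+1}^+\neq u_l^-$ for all large $j$. If every $l$ were good then, for a large fixed $j$, the product in \eqref{eq:rectangle} would be collapsing. Let $l$ be the largest index that is not good. We may assume that $v_l^ju_{l+1}^+=u_l^-$ for all $j$. Then $u_{l+1}^+\in\Lambda_\alpha$ for some $\alpha$, and we may assume $v_l^j=ca'_j$ with $c$ fixed and $a'_j\in A(\alpha)$.

Write $u_{l+1}^i=a_i\tilde u^i$ as in Lemma~\ref{lem:peel}. Replace $u_{l+1}^i$ by $\tilde u^i$ and $u_l^i$ by $u_l^ica_ic^{-1}$. This preserves \eqref{eq:rectangle}, and changes each boundary by one $\alpha$-parallelogram and boundedly many edges. If a side now has a constant subsequence, we are done by induction. Otherwise $l$ has become good, because the points $ca'_j\tilde u^+$ are distinct, and the larger indices remain good. Repeating this at most $r-1$ times must produce a constant side.
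\end{proof}

\subsection{A height function}
Fix $\cA$ as in Proposition~\ref{prop:boundary}, and let $\hat d$ be the corresponding relative metric. A \emph{flat} is a coset $gE(\alpha)$ with $\alpha\in\cA$. Its \emph{level} is its $\hat d$-distance from $1$.

For each $\alpha\in\cA$ choose, $A(\alpha)$-equivariantly, a neighbour closer to $A(\alpha)$ for each vertex of the Cayley graph outside $A(\alpha)$. Following these neighbours, which we call \emph{descending}, defines an equivariant closest point projection $\pi_\alpha\colon G\to A(\alpha)$. For a flat $F=gE(\alpha)$ put
\[o_F=g\pi_\alpha(g^{-1}),\qquad\pi_F(y)=\pi_\alpha(o_F^{-1}y).\]
Then $\pi_F(1)=\pi_F(o_F)=1$. Write $|\cdot|$ for word length in $G$. By the properties of projections in relatively hyperbolic groups \cite[Sections 1 and 2]{Sisto}, there is $C$ such that the following hold.
\begin{itemize}
\item[(P1)] Each $\pi_F$ is $C$-Lipschitz, and $\pi_F(F')$ has diameter at most $C$ for flats $F'\neq F$.
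\item[(P2)] If $\pi_F(x)$ and $\pi_F(y)$ are more than $C$ apart, then every $\hat d$-geodesic from $x$ to $y$ has an edge lying in $F$ and in no other flat. Any edge in $F$ of any $\hat d$-geodesic from $x$ to $y$ has word length at most $|\pi_F(x)^{-1}\pi_F(y)|+C$.
\end{itemize}
If the $(\ell+1)$st edge of a $\hat d$-geodesic from $1$ lies in $F$, then $F$ has level $\ell$. So $|\pi_F(y)|>C$ implies that $\hat d(1,y)$ exceeds the level of $F$, and that $|\pi_{F'}(y)|\leq C$ for all other flats $F'$ of that level.

Since $G$ has a loxodromic element \cite{Osin2}, there is a periodic path $\xi\colon\Z\to G$ with $\xi(0)=1$ which is a quasi-geodesic for $\hat d$. The lengths $|\pi_F(\xi(t))|$ are uniformly bounded. Indeed, only a segment of $\xi$ of bounded length comes $\hat d$-close to $F$, and (P2) applies to the two remaining rays.

Choose injective homomorphisms $\chi_\alpha\colon A(\alpha)\to\R$ and put $\chi_F=\chi_\alpha\circ\pi_F$. Let $\varphi(t)=\max\{t,-\sqrt2\,t\}$ and define
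\[H(y)=\max\Bigl\{\hat d(1,y),\ \sup_F\varphi(\chi_F(y))\Bigr\}.\]
By (P1), $H$ is Lipschitz, and
\begin{equation}\label{eq:height}
H(y)=\max\{H(o_F),\varphi(\chi_F(y))\}+O(1)\quad\text{for }y\in F.
\end{equation}
The sets $\{H<R\}$ may be infinite, but we can still go round them.

\begin{lemma}\label{lem:detour}
For every $R$ and all large $n$, the vertices $\xi(-n)$ and $\xi(n)$ are joined by a path on which $H\geq R$.
\end{lemma}

\begin{proof}
Let $H_\ell(y)$ be the maximum of $H(y)$ and the numbers $|\pi_F(y)|$ for flats $F$ of level at least $\ell$. For an integer $R>C$, the inequality $H_R\geq R$ implies $H\geq R$. So it suffices to prove the lemma for each $H_\ell$, which we do by induction. By (P2) the sets $\{H_0<R\}$ are finite, so the case $\ell=0$ is one-endedness.

Assume the lemma for $H_\ell$, and let $R$ be large. Call a vertex \emph{bad} if $H_{\ell+1}<R$ there. Take a metric neighbourhood of $A(\alpha)$ containing the $R(R+C)$-neighbourhood of $E(\alpha)$, and let $N_\alpha$ be its union with the finite components of its complement. This set consists of finitely many $A(\alpha)$-orbits, so it is not all of $G$. For a flat $F$ of level $\ell$ put
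\[T_F=\{y\in o_FN_\alpha\mid|\chi_F(y)|<R\}.\]
By (P2), a bad vertex with $|\pi_F(y)|>C$ lies in $T_F$. No vertex with $|\chi_F|\geq R$ is bad. As $R$ is large, any two points of $F^+=\{y\in o_FA(\alpha)\mid\chi_F(y)\geq2R\}$ are joined by a path on which $\chi_F\geq R$.

We claim that each vertex $y\notin T_F$ adjacent to $T_F$ is joined to $F^+$ by a path outside $T_F$, of length bounded in terms of $R$. Translate so that $o_F=1$. If $y\in N_\alpha$ then $|\chi_F(y)|\geq R$. Descend to $A(\alpha)$, and then follow backwards a translate of a fixed descending path that starts outside $N_\alpha$. This keeps $\chi_F$ constant. So we may assume that $y$ lies outside $N_\alpha$, in one of finitely many $A(\alpha)$-orbits.

By one-endedness, the component of the complement of $N_\alpha$ containing $y$ has infinitely many vertices adjacent to $N_\alpha$. It is therefore preserved by some $a\in A(\alpha)$ with $\chi_\alpha(a)>0$. Follow boundedly many translates of a path from $y$ to $ay$ in this component until $\chi_F\geq2R$, and then descend. This proves the claim.

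Now take a path from $\xi(-n)$ to $\xi(n)$ on which $H_\ell\geq R'$, where $R'$ is large in terms of $R$, and whose endpoints have $\hat d(1,\cdot)\geq R'$. A bad vertex $y$ on it has $|\pi_F(y)|\geq R'$ for some $F$ of level $\ell$, so $y\in T_F$. Take the maximal subpath in $T_F$ through $y$, extended by one vertex at each end. By (P1), every term in the definition of $H_\ell$ other than $|\pi_F|$ is bounded there in terms of $R$. So the subpath does not reach the endpoints, and $|\pi_F|\geq R'$ along it. In particular, distinct subpaths of this kind share no edge.

Replace each of them by the two paths given by the claim, joined by a path on which $\chi_F\geq R$. On the former we have $|\pi_F|>C$ and are outside $T_F$. So no bad vertex remains.
\end{proof}

The next step is a parity argument of the kind used in \cite{Timar}.

\begin{lemma}\label{lem:level}
For every $R\geq1$ there is a path from the positive ray of $\xi$ to the negative ray on which $H=R+O(1)$, with a constant independent of $R$.
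\end{lemma}

\begin{proof}
Fix a finite presentation of $G$. Consider the edges from $\{H<R\}$ to $\{H\geq R\}$, with the equivalence relation generated by lying on a common relator cycle. Each equivalence class is crossed an even number of times by every relator cycle, and hence by every closed path. For large $n$, the path $\xi[0,n]$ crosses one of these sets of edges an odd number of times. The path of Lemma~\ref{lem:detour} does not cross it, so $\xi[-n,0]$ does. The relator cycles relating the two crossings contain the required path.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:oneended}}
Close up the path of Lemma~\ref{lem:level} by a segment of $\xi$, to get a trivial word. Since $H$ is Lipschitz, for large $R$ the segment contains $\xi[0,\lfloor\sqrt R\rfloor]$. Mark the letters of this part, take a balanced cut, and let $\nu$ be its boundary. By Proposition~\ref{prop:boundary}, $\nu$ differs by boundedly many edges from $\sum_F\nu_F$. Here $F$ runs over boundedly many flats, and $\nu_F=\sum n_y[y]$ is a sum of boundedly many parallelograms in $F$. Since $A(\alpha)$ is normal in $E(\alpha)$ and $\pi_\alpha$ is equivariant,
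\begin{equation}\label{eq:moments}
\sum n_y=0\qquad\text{and}\qquad\sum n_y\chi_F(y)=0.
\end{equation}

Let $R\to\infty$ along a subsequence on which the form of these sums, and the ordering of the flats by level, are constant. Consider all the points that occur, including the cut points and the $o_F$. We may assume that the distance between any two of them, and the value of $|H-R|$ at each, is bounded or tends to infinity. Group the points at bounded distance into \emph{clusters}. Call a cluster \emph{outer} if $|H-R|$ is bounded on it. Write $\overline\nu$ and $\overline\nu_F$ for the images in the free abelian group on the clusters that are not outer. Then $\overline\nu=\sum_F\overline\nu_F$.

We claim that every $\overline\nu_F$ is zero. If not, take $F$ of greatest level with $\overline\nu_F\neq0$. Suppose its support contains a cluster other than that of $o_F$. Then $|\pi_F|\to\infty$ on this cluster, so it contains no point of $\xi$. As it is not outer, it contains no cut point at all. It therefore lies in the support of some other $\overline\nu_{F'}$. By (P1), $|\pi_F|>C$ on all of $F'$, so $F'$ has greater level than $F$. This is a contradiction.

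So the support of $\overline\nu_F$ is exactly the cluster of $o_F$, and $|H(o_F)-R|\to\infty$. Every other cluster with non-zero coefficient in $\nu_F$ is outer. By \eqref{eq:height}, on such a cluster $\chi_F$ is $R+O(1)$ or $-R/\sqrt2+O(1)$. Let the integers $m_+$ and $m_-$ be the total coefficients of the two kinds. By \eqref{eq:moments}, $(m_+-m_-/\sqrt2)R=O(1)$, so $m_+=m_-=0$. The first equation in \eqref{eq:moments} now shows that the cluster of $o_F$ has coefficient zero. This proves the claim.

Hence each cluster that is not outer contains an even number of cut points. On the marked segment $H=O(\sqrt R)$, so a cluster meeting it is not outer. All the cut points of such a cluster lie on a segment of $\xi$ of bounded length. Passing this segment does not change whether we are inside the cut. So all but boundedly many marked letters are on the same side, which contradicts balance. \qed

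\section{The classification and its applications}\label{sec:main}

\begin{theorem}\label{thm:main}
For a finitely generated group $G$ the following are equivalent:
\begin{enumerate}
\item\label{it:mcf} the word problem of $G$ is \MCF;
\item\label{it:graph} $G$ is the fundamental group of a finite graph of groups with finite edge groups and finitely generated virtually abelian vertex groups;
\item\label{it:free} $G$ has a finite index subgroup which is a free product of finitely many finitely generated free abelian groups.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume \eqref{it:mcf}. By Proposition~\ref{prop:relhyp}, $G$ is finitely presented. By \cite{Dunwoody} it is the fundamental group of a finite graph of groups with finite edge groups, whose vertex groups are finitely generated and finite or one-ended. They have \MCF\ word problem, so Theorem~\ref{thm:oneended} gives \eqref{it:graph}.

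Assume \eqref{it:graph}. In each vertex group $G_v$ choose a free abelian normal subgroup $A_v$ of finite index. Replacing each $G_v$ by $G_v/A_v$ gives a virtually free quotient of $G$. Take the preimage of a free normal subgroup of finite index. It acts cocompactly on the Bass--Serre tree, with trivial edge stabilisers and with vertex stabilisers conjugate to the $A_v$. This gives \eqref{it:free}.

Finally, \eqref{it:free} implies \eqref{it:mcf} by \cite{Ho}, \cite{KS} and \cite[Lemma 3]{GKS}.
\end{proof}

\begin{corollary}\label{cor:apps}
Let $G$ be a finitely generated group with \MCF\ word problem.
\begin{enumerate}
\item $G$ is finitely presented, residually finite and virtually torsion-free. In particular its torsion subgroups are finite, of bounded order.
\item If $G$ does not contain $F_2$ then it is virtually abelian.
\item\label{it:noZ2} If $G$ does not contain $\Z^2$, for example if it is hyperbolic, then its word problem is context-free.
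\item\label{it:distortion} Every finitely generated subgroup of $G$ is undistorted.
\end{enumerate}
\end{corollary}

\begin{proof}
The first three parts follow from Theorem~\ref{thm:main}\eqref{it:free} and \cite{MS}. The free products in question are limit groups, so their finitely generated subgroups are retracts of finite index subgroups \cite{Wilton}. This gives the last part.
\end{proof}

\subsection{Discussion}
Corollary~\ref{cor:apps}\eqref{it:distortion} answers \cite[Question 8]{GKS}. The other cases raised in that paper can also be read off. Closed hyperbolic surface groups are excluded by Corollary~\ref{cor:apps}\eqref{it:noZ2}. A right-angled Artin group has \MCF\ word problem exactly when its graph is a disjoint union of cliques, which covers the group $F_2\times\Z$ mentioned in \cite{DEFL}.

Our argument does not determine the least $k$ for which a given group in Theorem~\ref{thm:main} has $k$-\MCF\ word problem. For upper bounds see \cite{GMS,KS}.

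\end{document}
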